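\documentclass{amsart}

\usepackage{palatino}
\usepackage{parskip}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\kk}{\mathbf{F}}
\newcommand{\OP}{\operatorname}
\newcommand{\Sym}{\OP{Sym}}
\newcommand{\Ext}{\OP{Ext}}
\newcommand{\Hom}{\OP{Hom}}
\newcommand{\Perf}{\OP{Perf}}
\newcommand{\Cone}{\OP{Cone}}
\newcommand{\cp}[1]{\CC\PP^{#1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\aA}{\mathcal{A}}

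\title{Floer cohomology of homogeneous Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a monotone Lagrangian submanifold $L$ which is an orbit, with arbitrary stabiliser, of a Hamiltonian action of a compact connected Lie group. We prove that $L$ carries a local system with non-vanishing Floer cohomology if and only if the higher Seidel classes of the action are nilpotent in some summand of quantum cohomology. For linear actions on $\cp{n}$ this says that the characteristic divides an integer computed from the weights, in which case $L$, if orientable, split-generates the Fukaya category. For the Chiang Lagrangian the integer is 10.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homogeneous Lagrangian submanifolds}

The Floer cohomology of an orbit of a nonabelian group can depend sharply on the ground field. Evans and Lekili \cite{EL1} showed, by listing holomorphic discs, that the Chiang Lagrangian $L_\Delta\subset\cp{3}$ \cite{Chiang} has non-zero Floer cohomology only in characteristic 5, where it generates the Fukaya category. Konstantinov \cite{Kon} then found a rank two local system on $L_\Delta$ with non-zero Floer cohomology in characteristic 2. Further orbits have been treated case by case \cite{Iri,EL2,Sm1,Sm2,Sm3}. Our aim is a single criterion which covers all monotone orbits.

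\begin{dfn}
Let $X$ be a closed, simply-connected, monotone symplectic manifold with a Hamiltonian action of a compact connected Lie group $K$. If an orbit $L$ is a monotone Lagrangian submanifold, we call $(X,L)$ {\em $K$-homogeneous}.
\end{dfn}

Unlike in \cite{EL1}, no complex structure is involved. After passing to a finite cover, we assume that $K$ is the product of a torus and a simply-connected group $K_s$.

Fix an algebraically closed field $\kk$ of characteristic $p\geq 0$. We call $L$ {\em admissible} if it meets the usual requirements for Floer theory over $\kk$: its minimal Maslov number is at least 2, and it is orientable and spin unless $p=2$. Savelyev \cite{Sav1} extended the Seidel representation to a ring homomorphism
\[\Phi\colon H_*(\Omega K;\kk)\to QH^*(X;\kk),\]
which counts holomorphic sections of the bundles over $S^2$ clutched by a cycle of loops.

\begin{mainthm}\label{thm:main}
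Let $(X,L)$ be $K$-homogeneous and let $e\in QH^*(X;\kk)$ be a primitive idempotent. Consider the condition
\begin{equation}\tag{N}\label{eq:N}
e\,\Phi(a)\mbox{ is nilpotent for all }a\in H_j(\Omega K;\kk)\mbox{ and all }j>0.
\end{equation}
\begin{enumerate}
\item[(a)] (Corollary \ref{cor:nondisp}) If \eqref{eq:N} holds then $L$ is not displaceable from itself, or from any brane $L'$ with $e\cdot HF^*(L',L')\neq 0$.
\item[(b)] (Proposition \ref{prp:vanish}) If $L$ is admissible and \eqref{eq:N} fails then $e\cdot HF^*((L,E),(L,E))=0$ for every brane $(L,E)$ supported on $L$.
\item[(c)] (Proposition \ref{prp:nonvanish}) If $L$ is admissible and \eqref{eq:N} holds then there is an irreducible local system $E$ of finite rank with $e\cdot HF^*((L,E),(L,E))\neq 0$.
\end{enumerate}
\end{mainthm}

The proof does not enumerate any discs on $L$. We translate \eqref{eq:N} into the non-vanishing of a Floer group in $T^*K\times X\times X$, and then show that this group is detected by local systems on $K\times L\times L$.

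\begin{rmk}
The closest earlier result is the generation theorem of Evans and Lekili \cite{EL2}, which builds on ideas of Teleman \cite{Tel1}. Their argument gives the criterion when $K$ acts freely on $L$ and $H^*(K;\ZZ)$ has no $p$-torsion, and they anticipate an extension to finite stabilisers. We use their functor and their idea of nilpotent Koszul complexes. For a stabiliser of positive dimension, the geometric composition on which they rely is not even transverse. Proposition \ref{prp:detect} replaces it and is the main new step.
\end{rmk}

\subsection{Lagrangians in projective space}

Suppose that $K$ acts on $\cp{n}=\PP(V)$ through a unitary representation $V$. Let $T\subset K_s$ be a maximal torus. A {\em coweight} is an element $\lambda\in\OP{Lie}(T)$ with $\exp(\lambda)$ central in $K_s$. It acts on the weight space of a weight $w$ by $e^{2\pi i w(\lambda)}$. We identify $w$ with $c_1(K_s\times_T\CC_w)$ and set
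\[c_\lambda=\prod_w(1+w)^{\lfloor w(\lambda)\rfloor}\in H^*(K_s/T;\ZZ),\]
where $w$ runs over the weights of $V$ with multiplicity. Let $\delta(V)$ be the greatest integer dividing $c_\lambda-1$ for all coweights $\lambda$, with $\delta(V)=0$ if all these classes vanish.

\begin{mainthm}\label{thm:cpn}
Let $(\PP(V),L)$ be $K$-homogeneous, with $L$ admissible.
\begin{enumerate}
\item[(a)] (Proposition \ref{prp:delta}) Some local system on $L$ has non-zero Floer cohomology over $\kk$ if and only if $\delta(V)=0$ in $\kk$.
\item[(b)] (Corollary \ref{cor:gen}) In that case $L$ is not displaceable from the Clifford torus. If $L$ is orientable then its irreducible local systems split-generate the Fukaya category of $\PP(V)$ over $\kk$.
\item[(c)] (Lemma \ref{lma:dynkin}) The integer $\delta(V)$ divides the Dynkin index of $V$ with respect to each simple factor of $K_s$. In particular, if $K_s$ acts non-trivially then every brane on $L$ is zero in characteristic 0.
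\end{enumerate}
\end{mainthm}

In Section \ref{sct:examples} we work out the following consequences.

\begin{maincor}\label{cor:examples}
\begin{enumerate}
\item[(a)] The Chiang Lagrangian has $\delta=10$. It supports a non-zero brane exactly in characteristics 2 and 5, and split-generates in both.
\item[(b)] The Lagrangian $SU(6)$-orbit in $\PP(\Lambda^3\CC^6)$ has $HF^*(L,L;\ZZ/2)\neq 0$. The Lagrangian orbits of $SU(7)$ in $\PP(\Lambda^3\CC^7)$ and of $SU(8)$ in $\PP(\Lambda^3\CC^8)$ support no non-zero brane in any characteristic.
\item[(c)] The tetrahedral Lagrangian $L_T$ of \cite{EL1} supports a non-zero brane in every characteristic.
\end{enumerate}
\end{maincor}

\begin{rmk}
Part (a) accounts for the primes found in \cite{EL1} and \cite{Kon}: they are the factors of the Dynkin index of $\Sym^3\CC^2$. Part (c) should be compared with Smith's theorem \cite{Sm1} that $L_T$, with the trivial local system, can only be non-zero in characteristic 2.
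\end{rmk}

\begin{rmk}
We do not identify the local system $E$ or compute its Floer algebra, and we do not prove split-generation for general $X$. We also leave open whether $L$ is displaceable when \eqref{eq:N} fails for every $\kk$ and $e$.
\end{rmk}

\subsection{Conventions}

We use monotone Floer theory as in \cite{She}, with Novikov variable 1, and allow it to be ungraded if $p=2$. The background class is zero on $X$ and $w_2(X)$ on $X^-=(X,-\omega)$. Local systems have finite rank. They enter only through parallel transport along the boundaries of curves \cite{Dam,Ab3,Kon}, and we include them in all the Floer-theoretic constructions we quote. The weighted count of Maslov 2 discs is a parallel endomorphism $\mm_0(E)$ of $E$ \cite{Kon}. For a {\em brane} we require it to be a scalar, which is automatic if $E$ is irreducible.

\part{Floer cohomology of Lagrangian orbits}

\section{Modules over chains on a loop space}

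\subsection{Truncation}

Let $P$ be a closed connected manifold and $R=C_{-*}(\Omega P;\kk)$. The derived category of $R$ is the category of local systems of complexes on $P$. We write $\Perf(R)$ for the thick subcategory generated by $R$, and call a module {\em finite} if its total cohomology is finite-dimensional. Since $R$ lies in degrees $\leq 0$, modules have truncations, and those with cohomology in degree zero are the representations of $\pi_1(P)$. This gives three standard facts.
\begin{enumerate}
\item[(T1)] If $H^{>0}(Y)=0$ and $E$ is a representation then $\Ext^{<0}(Y,E)=0$ and $\Ext^0(Y,E)=\Hom_{\pi_1(P)}(H^0(Y),E)$.
\item[(T2)] A perfect module $A$ is bounded above, and there is a constant $c$ such that $H^{>m}(Y)=0$ implies $\Ext^{>m+c}(A,Y)=0$.
\item[(T3)] A non-zero finite module $S$ fits in an exact triangle $S'\to S\to E[d]$, where $E$ is an irreducible quotient of its top cohomology group and $\dim H^*(S')<\dim H^*(S)$.
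\end{enumerate}

\begin{thm}[{Abouzaid \cite{Ab1,Ab2}, \cite[Theorem 1.3]{Ab3}}]\label{thm:abouzaid}
Assume that $P$ is orientable and spin if $p\neq 2$. The wrapped Floer algebra of a cotangent fibre $T^*_xP$ is quasi-isomorphic to $R$. The functor $CW^*(T^*_xP,-)$ embeds the $\ZZ$-graded wrapped Fukaya category of $T^*P$, including its objects with finite rank local systems, fully faithfully in $\Perf(R)$.
\end{thm}

The zero-section meets a fibre once. So, suitably graded, its irreducible local systems are sent to the finite-dimensional irreducible representations of $\pi_1(P)$ in degree zero. We use the same letter for both.

\subsection{Groups}

Take $P=K$. The algebra $H_*(\Omega K;\kk)$ is commutative, finitely generated and concentrated in even degrees \cite{Bott}. Convolution on $K$ makes the derived category monoidal with unit $R$. Hence each homogeneous $a\in H_*(\Omega K;\kk)$ acts on every module $Y$ by a graded endomorphism $a_Y$, naturally in $Y$. For a character $\xi$ of $\pi_1(K)$, let $\kk_\xi\in\Perf(R)$ be the corresponding rank one module.

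\begin{lma}\label{lma:koszul}
Let $F$ be an exact $\kk$-linear functor from $\Perf(R)$ to a 2-periodic triangulated category. Suppose that each $F(a_R)$ is a scalar plus a nilpotent.
\begin{enumerate}
\item[(i)] If $F(a_R)$ is invertible for some $a$ of positive degree then $F(\kk_\xi)=0$ for all $\xi$.
\item[(ii)] Otherwise there is a $\xi$ such that $F(\kk_\xi)$ split-generates $F(R)$.
\end{enumerate}
\end{lma}
\begin{proof}
By naturality, the modules $Y$ for which $F(a_Y)$ is invertible form a thick subcategory, and so do those for which it is nilpotent. Either property therefore passes from $R$ to all perfect modules. A class of positive degree acts as zero on $\kk_\xi$ by (T1). This proves (i).

For (ii), let $\xi(z)$ be the scalar part of $F(z_R)$ for $z\in\pi_1(K)$. Choose homogeneous generators $a_1,\ldots,a_r$ of the maximal ideal which annihilates $\kk_\xi$. Each $F(a_i)$ is nilpotent. Define $Y_0=R$ and $Y_i=\Cone\big((a_i^{n_i})_{Y_{i-1}}\big)$, with $n_i$ so large that $F$ kills the morphism being coned. Then $F(Y_{i-1})$ is a summand of $F(Y_i)$, so $F(R)$ is a summand of $F(Y_r)$.

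The cohomology of $Y_r$ is finitely generated over $H_*(\Omega K;\kk)$ and is killed by a power of each $a_i$. So $Y_r$ is finite and, by (T3), is an iterated cone of shifts of $\kk_\xi$.
\end{proof}

\subsection{Homogeneous spaces}

\begin{lma}\label{lma:finite}
Suppose that a compact connected Lie group $G$ acts transitively on $P$. Let $A$ and $Y$ be perfect modules with $\Ext^*(A,Y)$ finite-dimensional. Then there is a morphism from $Y$ to a finite module which is injective on $\Ext^*(A,-)$.
\end{lma}
\begin{proof}
A loop in $G$ gives an automorphism of the identity functor on local systems, so $\kk[\pi_1(G)]$ acts naturally on all modules. The image of $\pi_1(G)$ has finite index in $\pi_1(P)$, and each component of $\Omega P$ has finite Betti numbers. So each cohomology group of $R$, and hence of any perfect module, is finitely generated over $\kk[\pi_1(G)]$.

Let $z_1,\ldots,z_l$ generate the abelian group $\pi_1(G)$. Choose a non-zero polynomial $h$ such that $h(z_1)$ kills $\Ext^*(A,Y)$. The map $Y\to\Cone(h(z_1)_Y)$ is injective on $\Ext^*(A,-)$, and its target satisfies the same hypotheses as $Y$. Repeating this for $z_2,\ldots,z_l$ gives a map $Y\to Y'$, injective on $\Ext^*(A,-)$, where every $H^j(Y')$ is finite-dimensional.

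The truncation $\tau_{>-m}Y'$ is then finite. By (T2), the map $Y'\to\tau_{>-m}Y'$ is injective on $\Ext^{>c-m}(A,Y')$, and this is all of $\Ext^*(A,Y')$ when $m$ is large.
\end{proof}

\section{Detecting Floer cohomology with local systems}

\subsection{Overview}

Let $M$ be a monotone symplectic manifold which is closed, or the product of a closed manifold with a cotangent bundle. Let $P\subset M$ be an admissible monotone Lagrangian with minimal Maslov number $N$, diffeomorphic to a homogeneous space of a compact connected Lie group. If $p\neq 2$, assume that the background class vanishes on $P$. We write $\nu^*Z\subset T^*P$ for the conormal bundle of $Z\subset P$.

\begin{prp}\label{prp:detect}
Let $B,C\subset M$ be closed branes with $\mm_0=0$. Suppose there are a Weinstein neighbourhood $U$ of $P$ and closed connected submanifolds $Z_B,Z_C\subset P$ such that:
\begin{enumerate}
\item[(i)] $B$ and $C$ coincide in $U$ with $\nu^*Z_B$ and $\nu^*Z_C$, and $B\cap C\subset P$;
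\item[(ii)] $\pi_1(Z_B)\to\pi_1(B)$ and $\pi_1(Z_C)\to\pi_1(C)$ are surjective;
\item[(iii)] for some metric on $P$, no non-constant geodesic leaves $Z_B$ orthogonally and meets $Z_C$ orthogonally.
\end{enumerate}
Then there is a morphism $C\to W$ for which $HF^*(B,C)\to HF^*(B,W)$ is injective, where $W$ is a twisted complex of branes $(P,E)$ with $E$ irreducible and $\mm_0(E)=0$.
\end{prp}

As in Oh's spectral sequence \cite{Oh}, we view Floer theory in $M$ as a graded deformation of Floer theory in $T^*P$. There we approximate $C$ by local systems on the zero-section, in the manner of \cite{FSS,Ab3}. The deformation parameter has degree at least 2, and this lets us lift the approximations to $M$.

\subsection{A graded category}

Take $U$ to be a disc bundle and let $U'$ be the bundle of half the radius. Fix a compatible almost complex structure $J_0$. All domain-dependent almost complex structures below are generic and uniformly close to $J_0$. In $U\setminus U'$ the Lagrangians $B$ and $C$ are disjoint. By the monotonicity lemma there is an $\hbar>0$ such that any holomorphic curve which crosses $U\setminus U'$, and whose boundary in that region lies on $B\cup C$, has area at least $\hbar$. Let $\tau$ be the ratio of area to Maslov index for discs on $P$, and choose $0<2\epsilon<\min(\tau,\hbar)$.

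Perturb $B$ by a small Hamiltonian isotopy in $U'$, and choose graphs $P_t\subset U'$ of exact 1-forms, indexed by $t\in\QQ$. We arrange that all these Lagrangians are in general position, and that the Liouville form of $U$ has primitives on them whose sup-norms add up to less than $\epsilon$. Order them by
\[B<C<P_s<P_t\qquad(s<t).\]
Their parts in $U$ extend conically to exact Lagrangians in $T^*P$, which we grade. Every intersection point $x$ lies in $U'$ and so acquires a degree $|x|\in\ZZ$. We consider holomorphic polygons, without Hamiltonian terms, whose boundary labels are strictly increasing.

\begin{lma}\label{lma:area}
For a rigid polygon $u$ in $M$ with inputs $x_1,\ldots,x_d$ and output $x_0$, the integer
\[I(u)=2-d+|x_1|+\cdots+|x_d|-|x_0|\]
is a non-negative multiple of $N$. The polygons with $I(u)=0$ lie in $U$, and they are exactly the rigid polygons in $T^*P$.
\end{lma}
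\begin{proof}
By (ii), the boundary arcs of $u$ on $B$ and $C$ can be homotoped into $U'$ within $B$ and $C$, with their ends fixed. This changes neither area nor index. Retracting $U'$ onto $P$ then gives a class $\hat{u}\in\pi_2(M,P)$. By the index formula, the Maslov index of $\hat{u}$ is $I(u)$, which is therefore a multiple of $N$. Each Lagrangian occurs at most once on the boundary, so Stokes' theorem gives
\[|\omega(u)-\tau I(u)|<2\epsilon.\]
Since $\omega(u)>0$, we get $I(u)\geq 0$. If $I(u)=0$ then $\omega(u)<\hbar$, so $u$ lies in $U$. Conversely, a rigid polygon in $T^*P$ has $I=0$ and area less than $2\epsilon$, so it also lies in $U$.
\end{proof}

Let $q$ be a variable of degree $N$. Weighting $u$ by $q^{I(u)/N}$ gives operations $\mm_d$ of degree $2-d$ on a directed category $\aA$ over $\kk[q]$. Its objects are $B$, $C$ and the $(P_t,E)$ with $E$ irreducible. Setting $q=1$ gives a directed part of the monotone Fukaya category of $M$. By homogeneity, the $A_\infty$-relations hold over $\kk[q]$ with the usual exception: $\mm_1^2$ is $\pm q$ times the difference of the values of $\mm_0$ on source and target. This can be non-zero only if $N=2$.

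By Lemma \ref{lma:area}, $\aA/q$ is the directed Fukaya category of the corresponding Lagrangians in $T^*P$. Continuation maps give an $A_\infty$-functor from it to the wrapped category \cite{AS,GPS}. This functor is a quasi-isomorphism on the morphisms between each ordered pair, since the $P_t$ are compact and (iii) excludes Reeb chords between $\nu^*Z_B$ and $\nu^*Z_C$. By Theorem \ref{thm:abouzaid}, a twisted complex $Y$ over $\aA$ thus determines a module $\bar{Y}\in\Perf(R)$. If all terms of $Y_1$ precede all terms of $Y_2$ then, naturally,
\begin{equation}\label{eq:modq}
H^*(\hom(Y_1,Y_2)/q)\cong\Ext^*(\bar{Y}_1,\bar{Y}_2).
\end{equation}
In particular this group is finite-dimensional. Using (T2), we shift the grading so that $H^{>0}(\bar{C})=0$.

A finitely generated complex $\hH$ of free graded $\kk[q]$-modules has a {\em minimal model}. This is a homotopy equivalent complex on the module $H^*(\hH/q)[q]$, with differential divisible by $q$. It is obtained by cancelling the constant entries of the differential.

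\subsection{Towers}

\begin{dfn}
{\em Towers} are the twisted complexes defined inductively as follows. The object $C$ is a tower. Suppose that $Y$ is a tower, that $t$ exceeds every index occurring in $Y$, and that $\mm_0(E)=0$. If $f\colon Y\to(P_t,E)[d]$ is a closed morphism whose class in $\Ext^d(\bar{Y},E)$ is non-zero, then $\Cone(f)[-1]$ is a tower. An {\em extension} of $Y$ is a tower $Y'$ obtained from $Y$ by finitely many such steps. It comes with a projection $Y'\to Y$.
\end{dfn}

\begin{lma}\label{lma:bounded}
Every tower satisfies $H^{>0}(\bar{Y})=0$.
\end{lma}
\begin{proof}
Consider one step, with its triangle $E[d-1]\to\bar{Y}'\to\bar{Y}$. By induction and (T1) we have $d\geq 0$, and the claim is clear if $d\geq 1$. If $d=0$ then $H^0(\bar{Y})\to E$ is non-zero, hence surjective, so $H^1(\bar{Y}')=0$ too.
\end{proof}

\begin{lma}\label{lma:kill}
Let $Y$ be a tower with indices less than $t$, let $E$ be irreducible and let $d\in\ZZ$. There is an extension $Y'$, with indices less than $t$, such that $\Ext^j(\bar{Y},E)\to\Ext^j(\bar{Y}',E)$ vanishes for all $j\leq d$.
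\end{lma}
\begin{proof}
Choose $s<t$ exceeding the indices of $Y$, and write $\hH(Y)=\hom(Y,(P_s,E))$. Its differential $\partial=\partial_0+q\partial_1+\cdots$ squares to $\pm\mm_0(E)q$, so
\[\partial_0\partial_1+\partial_1\partial_0=\pm\mm_0(E).\]
If $\mm_0(E)\neq 0$ then $\Ext^*(\bar{Y},E)=0$ by \eqref{eq:modq}, and we are done. So assume that $\mm_0(E)=0$. There is an exact sequence
\begin{equation}\label{eq:les}
H^{j-N}\hH(Y)\xrightarrow{\ q\ }H^j\hH(Y)\to\Ext^j(\bar{Y},E)\to H^{j+1-N}\hH(Y).
\end{equation}
Lemma \ref{lma:bounded} and (T1) give $\Ext^{<0}(\bar{Y},E)=0$. The minimal model then shows that $H^{<0}\hH(Y)=0$.

We argue by induction on $d$, for all $Y$ and $t$ at once. The case $d<0$ has just been settled. Since $\Ext^d(\bar{Y},E)$ is finite-dimensional, it is enough to kill a single class $\phi$ in it.

Apply the case $d-1$ with $s$ in place of $t$. By \eqref{eq:les}, the resulting extension sends $H^j\hH$ into $q\cdot H^{j-N}\hH$ for all $j<d$. Doing this $d$ times gives an extension $Y_1$, with indices less than $s$, for which $H^j\hH(Y)\to H^j\hH(Y_1)$ vanishes for all $j<d$. The obstruction to lifting $\phi$ in \eqref{eq:les} has degree $d+1-N<d$, so it dies in $Y_1$. The pullback of $\phi$ therefore lifts to a closed morphism $f\colon Y_1\to(P_s,E)[d]$. If this pullback is zero we take $Y'=Y_1$. Otherwise we take $Y'=\Cone(f)[-1]$.
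\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:detect}]
Let $Y$ be a tower. Any morphism from $\bar{Y}$ to a finite module $S$ is killed by some extension. Indeed, take the triangle $S'\to S\to E[d]$ of (T3). Lemma \ref{lma:kill} kills the composite to $E[d]$, after which the morphism factors through $S'$, and we conclude by induction on $\dim H^*(S)$.

Apply this to the morphism given by Lemma \ref{lma:finite} with $A=\bar{B}$. We get an extension $Y'$ for which $\Ext^*(\bar{B},\bar{Y}')\to\Ext^*(\bar{B},\bar{Y})$ is zero. By \eqref{eq:modq}, the map $\hom(B,Y')\to\hom(B,Y)$ is divisible by $q$ on minimal models.

Starting from $C$ and repeating this $k$ times, we obtain a tower $Y$ for which
\begin{equation}\label{eq:ghost}
\hom(B,Y)\to\hom(B,C)
\end{equation}
is divisible by $q^k$ on minimal models. By Lemma \ref{lma:bounded} and (T2), the minimal model of the source is generated in degrees at most $c$, where $c$ depends only on $\bar{B}$. The target vanishes below some degree $a$, so the image of \eqref{eq:ghost} lies in degrees at least $a+kN$. If $a+kN>c$, the map is zero on generators, so \eqref{eq:ghost} is nullhomotopic. Now set $q=1$ and let $W$ be the cone of $Y\to C$.
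\end{proof}

\section{The moment correspondence}

\subsection{The functor of Evans and Lekili}

Let $(X,L)$ be $K$-homogeneous. An equivariant moment map $\mu$ is constant on the isotropic orbit $L$, so its value there is central, and we normalise it to be zero. This is the monotone normalisation: for a loop $\gamma$ in $K$ and $x\in L$, the action and index of the capped orbit $\gamma x$ are given by the area and Maslov index of a disc on $L$.

An equivariant Weinstein neighbourhood identifies the action near $L$ with the cotangent lift on $T^*L$, where the moment map vanishes only on the zero-section. Since $\mu^{-1}(0)$ is connected \cite{Kir}, we have $\mu^{-1}(0)=L$.

Put $M=(T^*K)^-\times X^-\times X$, with $T^*K$ trivialised by right translation. The {\em moment correspondence} is the Lagrangian
\[C=\{(g,\mu(gx),x,gx)\ :\ g\in K,\ x\in X\}\subset M.\]
Write $K_\xi$ for the zero-section with a rank one local system $\xi$, and $\Delta\subset X^-\times X$ for the diagonal. Quantum cohomology of $X$ will always act through the last factor. We quote the following.

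\begin{thm}[{Evans--Lekili \cite[Sections 5 and 6]{EL2}, Chow \cite[Theorem 1.5]{Chow}}]\label{thm:functor}
The correspondence $C$ induces an exact functor
\[\mathfrak{C}\colon\Perf(C_{-*}(\Omega K;\kk))\simeq D^\pi\mathcal{W}(T^*K)\to D^\pi\mathcal{F}(X^-\times X).\]
It sends $T^*_1K$ to $\Delta$, and the induced map on endomorphisms is $\Phi$. For a brane $\Lambda\subset X^-\times X$ with $\mm_0=0$ there is an isomorphism of $QH^*(X)$-modules
\begin{equation}\label{eq:fold}
\Hom^*(\Lambda,\mathfrak{C}(K_\xi))\cong HF^*(K_\xi\times\Lambda,C).
\end{equation}
\end{thm}

Here \eqref{eq:fold} is the definition of the functor by quilted strips, with the quilt folded, and it needs no assumption on stabilisers. The preprint \cite{Chow} supplies the identification of the map on endomorphisms with Savelyev's map.

\begin{cor}\label{cor:dichotomy}
If \eqref{eq:N} fails then $e\cdot HF^*(K_\xi\times\Lambda,C)=0$ for all $\xi$ and $\Lambda$. If \eqref{eq:N} holds then there is a $\xi$ such that $e\cdot HF^*(K_\xi\times\Lambda,C)\neq 0$ whenever $e\cdot HF^*(\Lambda,\Delta)\neq 0$.
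\end{cor}
\begin{proof}
Let $F$ be $\mathfrak{C}$ followed by projection to the image of $e$. The even part of $e\cdot QH^*(X)$ is a finite-dimensional local $\kk$-algebra, so each of its elements is a scalar plus a nilpotent. Apply Lemma \ref{lma:koszul} and \eqref{eq:fold}.
\end{proof}

For a brane $L'\subset X$, write $L'\times L'\subset X^-\times X$ for the product of the dual brane with $L'$. It has $\mm_0=0$, and $HF^*(L'\times L',\Delta)\cong HF^*(L',L')$.

\begin{cor}\label{cor:nondisp}
Theorem \ref{thm:main}(a) holds.
\end{cor}
\begin{proof}
Let $\psi$ be a Hamiltonian diffeomorphism. Take $\Lambda$ to be the graph of $\psi$, or $\psi(L')\times\psi(L')$. By Corollary \ref{cor:dichotomy}, $K\times\Lambda$ meets $C$. So $\Lambda$ contains a point $(x,gx)$ with $\mu(gx)=0$, and such a point lies in $L\times L$.
\end{proof}

\subsection{Vanishing}

Consider the symplectomorphism of $M$ given by
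\[\Psi(g,v,x,y)=(g,v+\mu(x),g^{-1}x,y).\]
It takes $K\times\Delta$ to $C$ and preserves $P=K\times L\times L$. It is bi-Lipschitz for a metric which is conical on $T^*K$, so it preserves geometric boundedness and induces isomorphisms on Floer cohomology. These are $QH^*(X)$-linear because $\Psi$ does not move the last coordinate.

\begin{prp}\label{prp:vanish}
Theorem \ref{thm:main}(b) holds.
\end{prp}
\begin{proof}
A composition series of $E$ filters its Floer complexes, so we may assume that $E$ is irreducible. Let $\Lambda=(L,E)\times(L,E)$.

The map $\Psi$ is the identity on $\{1\}\times L\times L$. The image of $\pi_1(K)$ in $\pi_1(L)$ is central, so it acts on $E$ by scalars. Hence pulling back by $\Psi$ changes the brane structure of $K_\xi\times\Lambda$ only by a rank one local system on the factor $K$; any change of spin structure is absorbed in it as a sign. For a suitable $\xi$, the K\"unneth formula therefore gives
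\[HF^*(K_\xi\times\Lambda,C)\cong H^*(K;\kk)\otimes HF^*(\Lambda,\Delta)\cong H^*(K;\kk)\otimes HF^*((L,E),(L,E)).\]
If \eqref{eq:N} fails then $e$ annihilates the left-hand side, by Corollary \ref{cor:dichotomy}.
\end{proof}

\subsection{Non-vanishing}

\begin{prp}\label{prp:nonvanish}
Theorem \ref{thm:main}(c) holds.
\end{prp}
\begin{proof}
By Corollary \ref{cor:dichotomy}, there is a $\xi$ such that $B=K_\xi\times\Delta$ has $e\cdot HF^*(B,C)\neq 0$. We check the hypotheses of Proposition \ref{prp:detect}.

The Lagrangian $P=K\times L\times L$ is monotone, admissible and homogeneous under $K^3$. If $p\neq 2$, the background class restricts to $w_1(L)^2=0$. Maslov 2 discs on $B$ correspond to spheres of Chern number one in $X$, which miss a generic point. So $\mm_0(B)=0$, and applying $\Psi$ gives $\mm_0(C)=0$. Put
\[Z_B=\{(g,x,x)\ :\ g\in K,\ x\in L\},\qquad Z_C=\{(g,x,gx)\ :\ g\in K,\ x\in L\}.\]

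(i) Use the equivariant Weinstein neighbourhood of $L$, and reverse the covectors in the first two factors of $M$. Then $B$ becomes $\nu^*Z_B$. The moment correspondence of a cotangent lift is the conormal bundle of the graph of the action, so $C$ becomes $\nu^*Z_C$. We have $B\cap C\subset P$ because $\mu^{-1}(0)=L$.

(ii) Both inclusions are copies of $K\times L\subset K\times X$, and $X$ is simply-connected.

(iii) Take a product metric. The velocity of a geodesic orthogonal to $Z_B$ has no $K$-component initially, and so has none at any time. The projection $Z_C\to L\times L$ is a submersion, since $K$ acts transitively on $L$. So a vector with no $K$-component which is orthogonal to $Z_C$ must vanish.

Proposition \ref{prp:detect} now gives an injection $HF^*(B,C)\to HF^*(B,W)$. It is a map of $HF^*(B,B)$-modules, so it commutes with $e$, and $e\cdot HF^*(B,W)\neq 0$. By the long exact sequences of $W$, some term $(P,E')$ has $e\cdot HF^*(B,(P,E'))\neq 0$. Hence $e$ does not annihilate the unit of $HF^*((P,E'),(P,E'))$.

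Since $\kk$ is algebraically closed, $E'$ is an exterior tensor product of irreducible local systems on the three factors of $P$. Let $E$ be the last of them. By the K\"unneth formula, $e$ does not annihilate the unit of $HF^*((L,E),(L,E))$.
\end{proof}

\part{Examples: projective spaces and quadrics}

\section{Projective space}

\subsection{The Seidel classes}

Let $\dim V=n+1$, so that $QH^*(\PP(V))=\kk[H]/(H^{n+1}-1)$. Bott periodicity, $\Omega U\simeq\ZZ\times BU$, gives a virtual bundle $\beta$ on $\Omega U(V)$ with two properties. It takes a product of families of loops to a sum. On a family of loops which rotate a varying subspace of $V$ once and fix its orthogonal complement, it is the bundle of those subspaces.

The next lemma is a form of a known computation \cite{Sav2,Chow}, and the resulting product over weights appears in Teleman's work on Coulomb branches \cite{Tel2}. We clutch so that the loop $z\mapsto z$ in $U(1)$ gives $\mathcal{O}(1)$. The opposite convention inverts loops and does not affect \eqref{eq:N}.

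\begin{lma}\label{lma:seidel}
If $a\in H_{2j}(\Omega U(V))$ is supported on loops of winding number $r$ then
\[\Phi(a)=\langle c(\beta)^{-1},a\rangle\,H^{-r-j},\]
where $c$ denotes the total Chern class.
\end{lma}
\begin{proof}
Both sides are ring homomorphisms. Map $\PP(V)$ to $\Omega U(V)$ by sending a line $\ell$ to the loop which rotates $\ell$. The classes $b_j=[\cp{j}]$, $0\leq j\leq n$, together with $b_0^{-1}$, generate the Pontryagin ring \cite{Bott}. On $\PP(V)$ the bundle $\beta$ is tautological, so the right-hand side sends $b_j$ to $H^{-1-j}=H^{n-j}$.

The loop attached to $\ell$ clutches $\PP(\ell\otimes\mathcal{O}(1)\oplus\ell^\perp\otimes\mathcal{O})$. The first summand defines a section $\sigma$ with normal bundle $\mathcal{O}(-1)^{\oplus n}$. It is regular, and every other holomorphic section has larger area. As $\ell$ varies in $\cp{j}$, the sections in the class $\sigma+d[\cp{1}]$ have expected complex dimension $j+d(n+1)$. This lies between $0$ and $n$ only for $d=0$. The sections $\sigma$ sweep out $\cp{j}$ in the fibre, so $\Phi(b_j)=H^{n-j}$.
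\end{proof}

\subsection{The criterion}

For a coweight $\lambda$, define
\[\gamma_\lambda\colon K_s/T\to\Omega K_s,\qquad \gamma_\lambda(gT)(t)=g\exp(t\lambda)g^{-1}\exp(-t\lambda).\]
Bott \cite[Theorem 1]{Bott} proved that, for a suitable $\lambda$, the image of $(\gamma_\lambda)_*$ generates the ring $H_*(\Omega K_s;\ZZ)$.

\begin{prp}\label{prp:delta}
For every primitive idempotent of $QH^*(\PP(V);\kk)$, condition \eqref{eq:N} is equivalent to $\delta(V)=0$ in $\kk$. Hence Theorem \ref{thm:cpn}(a) holds.
\end{prp}
\begin{proof}
The ideal $H_{>0}(\Omega K)$ is generated by $H_{>0}(\Omega K_s)$, and $\Phi$ factors through $H_*(\Omega U(V))$ by its definition. Since $H$ is invertible, Lemma \ref{lma:seidel} shows that \eqref{eq:N} holds exactly when $c(\beta)=1$ in $H^*(\Omega K_s;\kk)$. By Bott's theorem, this is equivalent to $c(\gamma_\lambda^*\beta)=1$ over $\kk$ for all $\lambda$.

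Let $A$ be the operator on $V$ which multiplies each weight space by $\lfloor w(\lambda)\rfloor$. The operator given by the fractional parts of the $w(\lambda)$ is a function of the central element $\exp(\lambda)$, so it commutes with $K_s$. Thus $\gamma_\lambda(gT)$ acts on $V$ as the loop $gz^Ag^{-1}z^{-A}$, where $z=e^{2\pi it}$. The two properties of $\beta$ give
\[\gamma_\lambda^*\beta=\sum_w\lfloor w(\lambda)\rfloor\big([K_s\times_T\CC_w]-1\big),\]
so $c(\gamma_\lambda^*\beta)=c_\lambda$. The last claim follows from Theorem \ref{thm:main}.
\end{proof}

\begin{lma}\label{lma:dynkin}
Theorem \ref{thm:cpn}(c) holds.
\end{lma}
\begin{proof}
The Dynkin index for a simple factor is the image of its generator under $\pi_3(K_s)\to\pi_3(U(V))=\ZZ$. Up to sign, this is the value of $c_1(\beta)$ on the corresponding class in $H_2(\Omega K_s;\ZZ)$. That class lies in the image of some $(\gamma_\lambda)_*$, so the value is divisible by $\delta(V)$. The index is non-zero for a factor which acts non-trivially.
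\end{proof}

\subsection{Split-generating the Fukaya category}

\begin{cor}\label{cor:gen}
Theorem \ref{thm:cpn}(b) holds.
\end{cor}
\begin{proof}
The split-closed derived Fukaya category is the sum of the summands attached to the primitive idempotents. Evans and Lekili \cite[Corollary 1.3.1 and Remark 1.2.3]{EL2} prove that each summand is split-generated by the Clifford torus with a rank one local system, and that any other non-zero object of the summand also split-generates it. By Proposition \ref{prp:delta}, condition \eqref{eq:N} holds in every summand. Now apply parts (a) and (c) of Theorem \ref{thm:main}.
\end{proof}

\section{Computations}\label{sct:examples}

\subsection{Orbits of $SU(m)$}

Each representation in Figure \ref{fig:table} has a Lagrangian orbit $L\subset\PP(V)$, and $|H_1(L;\ZZ)|\leq\dim V$ \cite{BG}. Multiplying a disc class by $|H_1(L;\ZZ)|$ gives a sphere class, so $L$ is monotone with minimal Maslov number at least 2.

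For $SU(m)$, Bott's theorem holds with the first fundamental coweight $\lambda$, so this coweight alone determines $\delta(V)$. The map $\gamma_\lambda$ factors through $\cp{m-1}$, and $c_\lambda$ lies in $\ZZ[x]/(x^m)$, where $x=c_1(\ell)$ for the tautological line $\ell$. To find $\gamma_\lambda^*\beta$, we expand $V$ using $\CC^m=\ell\oplus\ell^\perp$ and weight each term by its degree in $\ell$. Up to trivial bundles, $\Sym^2$, $\Lambda^2$ and $\Lambda^3$ give
\[m\ell+\ell^2,\qquad m\ell-\ell^2,\qquad\tbinom{m}{2}\ell-m\ell^2+\ell^3.\]
For $\Sym^3\CC^2$ we get $3\ell^3+2\ell+\ell^{-1}$.

\begin{figure}[htb]
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$V$ & $c_\lambda$ & primes dividing $\delta(V)$\\ \hline
$\Sym^3\CC^2$ & $1+10x$ & $2$, $5$\\
$(\CC^m)^{\oplus m}$ & $(1+x)^m$ & $p$, if $m$ is a power of $p$\\
$\Sym^2\CC^m$ & $(1+x)^m(1+2x)$ & $2$, if $m$ is a power of $2$\\
$\Lambda^2\CC^m$, $m\geq 4$ even & $(1+x)^m(1+2x)^{-1}$ & $2$, if $m$ is a power of $2$\\
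$\Lambda^3\CC^6$ & $1+6x+18x^2+34x^3+\cdots$ & $2$\\
$\Lambda^3\CC^7$ & $1+10x+49x^2+\cdots$ & none\\
$\Lambda^3\CC^8$ & $1+15x+110x^2+522x^3+\cdots$ & none\\ \hline
\end{tabular}
\caption{The characteristics in which \eqref{eq:N} holds.}
\label{fig:table}
\end{center}
\end{figure}

We justify the last column. We have $(1+x)^m\equiv 1$ modulo $(p,x^m)$ exactly when $m$ is a power of $p$. For $\Sym^2\CC^2$ the class is $1+4x$. For $\Sym^2$ and $\Lambda^2$ with $m\geq 3$, if an odd prime divides the coefficient of $x$ then the coefficient of $x^2$ is $\pm 1$ modulo that prime. For $\Lambda^3\CC^6$,
\[c_\lambda=(1+x)^{15}(1+2x)^{-6}(1+3x)\equiv(1+x)^{16}\equiv 1\mod(2,x^6).\]
The other exclusions can be read from the displayed coefficients.

The first row is the Chiang Lagrangian, which is parallelisable; this proves Corollary \ref{cor:examples}(a). The second row is $PSU(m)\subset\cp{m^2-1}$, and it agrees with the computations for rank one local systems in \cite{Iri,EL2,Sm3}. For $\Lambda^3\CC^6$, the stabiliser of $[e_1\wedge e_2\wedge e_3+e_4\wedge e_5\wedge e_6]$ has four components. So $\pi_1(L)$ has order four, and the only irreducible local system in characteristic 2 is the trivial one. This proves Corollary \ref{cor:examples}(b).

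\subsection{Quadrics}

\begin{proof}[Proof of Corollary \ref{cor:examples}(c)]
The Lagrangian $L_T$ is an $SU(2)$-orbit with finite stabiliser in the quadric threefold, so it is monotone and admissible. By the presentation in \cite{EL1}, the quantum cohomology is $\kk[y]/(y^4-2y)$, where $y$ is the class of a line. It is $\ZZ/6$-graded with $|y|=4$. The ring $H_*(\Omega SU(2))$ is generated by one class of degree 2, whose image under $\Phi$ has degree $-2$ and is therefore a multiple of $y$. So \eqref{eq:N} holds for the local summand at $y=0$, and Theorem \ref{thm:main}(c) applies.
\end{proof}

The same degree argument applies to the three cases left open in \cite{IMMO}, where the other Gauss images of isoparametric hypersurfaces are shown to be non-displaceable. They are monotone Lagrangian orbits in the quadric $Q^n$.

\begin{cor}
The Gauss images which are orbits of $SO(3)$ in $Q^3$, of $SO(2)\times SO(k+2)$ in $Q^{2k+2}$ for $k\geq 1$, and of $SO(4)$ in $Q^6$ are not displaceable.
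\end{cor}
\begin{proof}
The kernel of multiplication by the hyperplane class is a non-zero direct factor of $QH^*(Q^n;\CC)$, supported in degrees divisible by $n$ \cite{Bea}. In the three cases, $H_*(\Omega K_s;\CC)$ is generated in degrees at most $2$, $2k$ and $2$, which are less than $n$. So the generators map to zero in this factor, and Theorem \ref{thm:main}(a) applies.
\end{proof}

\end{document}
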